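# Multiplicities in the strong monodromy conjecture for hyperplane arrangements

Claude

*Autonomous unpublished manuscript*

## INTRODUCTION

This paper is concerned with multiple roots of the Bernstein–Sato polynomial $b_f$. The strong monodromy conjecture of Igusa and Denef–Loeser [DL] makes two predictions about the topological zeta function $Z_{\rm top}$ of a polynomial $f$:

1) each pole of $Z_{\rm top}$ is a root of $b_f$;

2) the order of the pole is at most the multiplicity of the root, so that $b_fZ_{\rm top}$ is a polynomial.

For hyperplane arrangements, Budur, Mustaţă and Teitler [BMT] reduced 1) to their $n/d$-conjecture. After partial results [BSY], [W], [BW2], [SZ], that conjecture was proved by Davis and Yang [DY]. The reduction treats one edge of the arrangement at a time, whereas a multiple pole comes from several edges together. To our knowledge 2) has remained open. We prove it for all complex arrangements, reduced or not, along with its motivic form.

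We then compute $b_f$ for the arrangement of every finite complex reflection group. For symmetric groups this proves the conjecture of Bapat and Walters [BW1] on the Vandermonde determinant. The set of roots was known from work of Maisonobe [Mai] and Bath [Ba]; the multiplicities are new. Opdam's formula [O] concerns a different polynomial, the discriminant on the quotient.

Both results come from a lower bound for multiplicities which holds for arbitrary polynomials. The argument has a parallel in Tamarkin's treatment of renormalization [T]. There a singular function is regularized along the diagonals one after another. The regularization fails to commute with differential operators, the failure lives on the diagonals, and its iterations are indexed by flags of diagonals. Now $b_f(s)f^s=P(s)f^{s+1}$ is itself a differential equation, so the length of a flag with non-zero obstruction should bound a multiplicity from below. We carry this out with a product of subtraction operators of Bogolyubov–Parasyuk type. No theorem of [T] is used.

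The difficulty is to show that the obstruction is non-zero. For this we compare the given exponents with log canonical ones. The comparison, and the use of a Hodge filtration to make it, are due for a single root to [SZ] and [DY] respectively. Faces of the log canonical polytope were related to Bernstein–Sato ideals in [CL]. Our residue computation is a variant of Matsumoto's [Mat]. What we add is the transport of a $k$-fold residue, and a description of the poles of zeta functions to which it applies.

## 1. Content of the paper

Part I states the results and explains the easy case. Part II deduces all the results from the existence of one linear functional (Claim 4.1). Part III constructs this functional.

# PART I: Statements, naive version

## 2. What is to be proved?

### 2.1. Notations

The polynomial $b_f$ is the monic polynomial of least degree with $b_f(s)f^s\in\mathcal D[s]f^{s+1}$. Its roots are negative rational numbers [K]. It is the least common multiple of the local polynomials $b_{f,x}$, which do not change when $f$ is multiplied by a unit. If $f,g$ depend on disjoint sets of variables, then $b_{fg}$ divides $b_fb_g$. We write $\mu_f(\alpha)$ for the multiplicity of the root $-\alpha$, and $\mathbb N=\{0,1,\dots\}$.

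Let $f=f_1^{m_1}\cdots f_d^{m_d}$, where the $f_i$ are non-constant polynomials on $\mathbb C^n$ and $m_i\ge1$. Fix a smooth projective $Y$ and a birational morphism $\pi:Y\to\mathbb P^n$. We require that $\pi$ be an isomorphism over $\mathbb C^n\setminus\{f=0\}$, and that the complement of this set in $Y$ be a simple normal crossing divisor $\bigcup D_j$.

Call $D_j$ *finite* if its image meets $\mathbb C^n$. Put
$$\omega=\mathrm dx_1\wedge\dots\wedge \mathrm dx_n,\qquad \nu_j=1+\operatorname{ord}_j\omega,\qquad N_j=\operatorname{ord}_jf .$$
For $a\in\mathbb Q^d$ put $F^a=\prod f_i^{a_i}$ and $a(D_j)=\sum a_i\operatorname{ord}_jf_i$. For a set $K$ of indices, $D_K$ is the intersection of the corresponding components, and $D_K^\circ$ is its part lying on no other component.

### 2.2. Zeta functions

The topological zeta function is
$$Z_{\rm top}(s)=\sum_K\chi\big(D_K^\circ\cap\pi^{-1}\mathbb C^n\big)\prod_{j\in K}\frac1{N_js+\nu_j}.$$
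The motivic zeta function is $Z=\sum_p v_pu^p$, where $v_p$ is the motivic volume of the set of arcs along which $f$ has order $p$. Both have local versions at each point $x$.

For an arrangement, $Z$ is a rational function $Z(\mathbb L,u)$ of $u$ and the Lefschetz class $\mathbb L$. The function $Z(q,q^{-s})$ is Igusa's zeta function at a place of good reduction with residue field $\mathbb F_q$, and its limit as $q\to1$ is $Z_{\rm top}$ [DL], [DL2].

### 2.3. Results

**Theorem 2.1.** *Let $f$ be a product of polynomials of degree one, with repetitions allowed.*

*a) $b_f(s)Z_{\rm top}(s)$ is a polynomial.*

*b) There are pairs of positive integers $(\kappa_i,\lambda_i)$ such that $\prod_i(s+\kappa_i/\lambda_i)$ divides $b_f(s)$ and*
$$Z(\mathbb L,u)\prod_i(1-\mathbb L^{-\kappa_i}u^{\lambda_i})\in\mathbb Z[\mathbb L^{\pm1},u].$$

*The same holds for the local zeta functions and $b_{f,x}$.*

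For a finite complex reflection group $W$, let $b_W$ be the Bernstein–Sato polynomial of the reduced equation of its reflecting hyperplanes.

**Theorem 2.2.** *We have $b_{W_1\times W_2}=b_{W_1}b_{W_2}$. If $W$ is irreducible of rank $n$ with $d$ reflecting hyperplanes, then*
$$b_W(s)=\operatorname*{lcm}_{W'}\,b_{W'}(s)\cdot\prod_{j=n}^{2d-n}\Big(s+\frac jd\Big),$$
*where $W'$ runs over the proper parabolic subgroups.*

For the symmetric group $S_l$ we have $n=l-1$ and $d=\binom l2$, and this is the formula conjectured in [BW1].

Here is the general bound.

**Theorem 2.3.** *Let $f$ be as in 2.1. Let $a\in\mathbb Q^d$ satisfy $a(D_j)\le\nu_j$ for all finite $D_j$, and let $J$ be the set of finite components for which equality holds. Let $0<\alpha\le1$ and $c\in\mathbb Q^d$ satisfy*
$$\alpha m-c\in\mathbb N^d,\qquad c(D_j)=\nu_j\quad(j\in J).$$
*If $k$ components from $J$ have a common point, then $\mu_f(\alpha)\ge k$.*

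No inequality is imposed on $c(D_j)$ for $j\notin J$.

## 3. The naive argument

This section is motivation only. Put $g=F^{\alpha m-c}$ and suppose that $c=a$. For a cutoff function $\varphi\ge0$, the integral $\int|g|^2|f|^{2s}\varphi$ converges for $s>-\alpha$. Its leading Laurent coefficient at $-\alpha$ is a sum of positive integrals over the deepest strata $D_K$, $K\subset J$. For suitable $\varphi$ the pole therefore has order at least $k$, and the functional equation gives $\mu_f(\alpha)\ge k$.

For general $c$ the integrals over the strata diverge, and their regularized values have no definite sign. This happens already for $f=x^4y(x+y)$ and $\alpha=1/3$. Here $c=(\frac43,\frac13,\frac13)$, while one can take $a=(\frac23,\frac23,\frac23)$.

We shall keep the holomorphic factor $gf^s\omega$ and replace its complex conjugate by another closed form. That form is chosen so that the leading coefficient is the positive one belonging to $a$.

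# PART II: The argument, with technicalities postponed

## 4. The functional $I_\sigma$

We work under the hypotheses of Theorem 2.3. We may assume that $k\ge1$ is the largest number of components from $J$ with a common point.

### 4.1. A convergence factor

Let $h$ be a general polynomial of large degree $e$. By Bertini's theorem, adding the pull-back of the projective hypersurface $h=0$ to $\bigcup D_j$ gives a simple normal crossing divisor $D$. From now on $D_j$ runs over all components of $D$. The new components, and those at infinity, are called *auxiliary*. The variety $U=Y\setminus D=\mathbb C^n\setminus\{fh=0\}$ is affine.

For rational $\varepsilon\in(\frac12,1)$ consider the multivalued functions
$$\Phi_\sigma=h^{-\varepsilon}F^{-c}f^\sigma,\qquad \hat\Phi=h^{-\varepsilon}F^{-a}.$$
Denote their orders along $D_j$ by $o_j+\sigma N_j$ and $\hat o_j$.

Along the new components $\nu_j=1$ and $o_j=\hat o_j=-\varepsilon$. Along each component at infinity, $h^{-\varepsilon}$ has order $\varepsilon e$ times a positive integer. So we can choose $e$, and then $\varepsilon$, in such a way that:

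- $\nu_j+\hat o_j\ge0$ for all $j$, with equality exactly for $j\in J$;
- $o_j\notin\mathbb Z$ for auxiliary $j$.

By hypothesis $o_j=\hat o_j=-\nu_j$ for $j\in J$.

Put $\nabla_\sigma=\mathrm d+\mathrm d\log\Phi_\sigma\wedge$. Call $\sigma\in\mathbb C$ *generic* if $o_j+\sigma N_j\notin\mathbb Z$ for all $j$. This excludes only countably many values.

**Claim 4.1.** *For generic $\sigma$ there are linear functionals $I_\sigma$ on the space of algebraic $n$-forms on $U$ with the following properties.*

*1) $I_\sigma(\nabla_\sigma\gamma)=0$ for every algebraic $(n-1)$-form $\gamma$ on $U$.*

*2) There is an integer $M$ such that, whenever $\beta$ has order at least $M$ along all finite components, $I_\sigma(\beta)$ is a rational function of $\sigma$ which is regular at $0$.*

*3) $I_\sigma(\omega)$ is a rational function of $\sigma$ with a pole of order exactly $k$ at $0$.*

### 4.2. Proof of Theorem 2.3

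Put $s=\sigma-\alpha$ and $g=F^{\alpha m-c}$. Then $g$ is a polynomial, invertible on $U$, and $\Phi_\sigma=gh^{-\varepsilon}f^s$.

Choose $l\geq 1$ so large that $f^lg^{-1}\omega$ has order at least $M$ along all finite components. Iteration of the functional equation gives
$$B(s)f^s=P(s)f^{s+l},\qquad B(s)=b_f(s)b_f(s+1)\cdots b_f(s+l-1).$$
Multiply by $gh^{-\varepsilon}\omega$, integrate by parts, and divide by $\Phi_\sigma$. We obtain
$$B(s)\,\omega=\frac{P(s)^*(gh^{-\varepsilon})}{gh^{-\varepsilon}}\,f^l\omega+\nabla_\sigma\gamma ,$$
where $P^*$ is the formal adjoint and $\gamma$ is algebraic on $U$.

The first term on the right is $f^lg^{-1}\omega$ times a polynomial in $x$, $h^{-1}$ and $\sigma$. By 1) and 2), $B(\sigma-\alpha)I_\sigma(\omega)$ is regular at $0$. By 3), $(s+\alpha)^k$ divides $B(s)$. Since $\alpha\le1$ and the roots of $b_f$ are negative, only the factor $b_f(s)$ can vanish at $-\alpha$. ∎

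## 5. Arrangements and their polytopes

Let $f_1,\dots,f_d$ be pairwise non-proportional linear forms spanning the dual of $\mathbb C^n$. Let $\mathsf M$ be their matroid and $r$ its rank function. For $S\subset\{1,\dots,d\}$ put $a(S)=\sum_{i\in S}a_i$.

### 5.1. The resolution

We obtain $Y$ by blowing up all intersections of the hyperplanes in $\mathbb P^n$, including the hyperplane at infinity, in order of increasing dimension [DP]. The finite components $D_S$ correspond to the non-empty flats $S$. We have $a(D_S)=a(S)$ and $\nu_S=r(S)$. The components belonging to a chain of flats have a common point.

### 5.2. The polytope

We use the following standard facts [Ed], [FS]. The convex hull of the indicator vectors of independent sets is
$$\mathcal P=\{a\in\mathbb R^d_{\ge0}:\ a(S)\le r(S)\text{ for all }S\}.$$
For $w\in\mathbb R^d_{\ge0}$, the maximum of $\langle a,w\rangle$ on $\mathcal P$ is
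$$\rho(w)=\int_0^\infty r(\{i:w_i>t\})\,\mathrm dt .$$

Call $S$ *tight* at $a$ if $a(S)=r(S)$. The face on which a chain $\emptyset=S_0\subset\dots\subset S_k$ is tight is the product of the base polytopes of the minors $(\mathsf M|S_j)/S_{j-1}$ and the independence polytope of $\mathsf M/S_k$. The base polytope of a connected matroid has codimension one.

Call a face $\Psi$ *positive* if it contains a point with all coordinates positive. Its normal cone $C_\Psi$ then lies in $\mathbb R^d_{\ge0}$, and $\rho$ is linear on it. Every face of $C_\Psi$ is the normal cone of a positive face.

**Lemma 5.1.** *Let $\Psi$ be a positive face of codimension $k$. The relative interior of $C_\Psi$ contains an integer vector with at least $k$ distinct positive coordinates. There is a chain of $k$ non-empty flats which are tight on $\Psi$.*

*Proof.* The vectors in $\mathbb R^d_{\ge0}$ with fewer than $k$ distinct positive coordinates form a set of dimension less than $k=\dim C_\Psi$. This gives the required vector $w$.

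For $a\in\Psi$, the equality $\langle a,w\rangle=\rho(w)$ forces each set $\{i:w_i>t\}$, $t>0$, to be tight. A set which is tight at a point with positive coordinates is a flat. ∎

**Claim 5.2.** *Let $\Psi$ be a positive face of codimension $k$, and let $0<\alpha\le1$ be rational. If $\alpha m\in\operatorname{aff}\Psi+\mathbb N^d$, then $\mu_f(\alpha)\ge k$.*

*Proof.* Apply Theorem 2.3 with $a$ a rational point in the relative interior of $\Psi$, and with $c\in\operatorname{aff}\Psi$. A flat which is tight at $a$ is tight on all of $\operatorname{aff}\Psi$. Lemma 5.1 supplies $k$ components from $J$ with a common point. ∎

## 6. Proof of Theorem 2.1

### 6.1. A formula for the local zeta function

The global zeta functions are linear combinations of the local ones. The coefficients are the classes, respectively the Euler characteristics, of the strata of the arrangement. These classes lie in $\mathbb Z[\mathbb L]$. It therefore suffices to treat the origin in the situation of Section 5.

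For $w\in\mathbb Z^d_{>0}$ put $S_p=\{i:w_i\ge p\}$ and
$$\mathsf M_w=\bigoplus_{p\ge0}(\mathsf M|S_p)/S_{p+1}.$$
The bases of $\mathsf M_w$ are the vertices of the face of $\mathcal P$ on which $w$ is maximal.

Consider an arc $\sum x_p\tau^p$. The forms $f_i$ have orders $w_i$ along it if and only if, for every $p$, the vector $x_p$ is killed by all $f_i$ with $w_i>p$ and by no $f_i$ with $w_i=p$. The set of such $x_p$ has class $\mathbb L^{n-r(S_p)}$ times the characteristic polynomial of $(\mathsf M|S_p)/S_{p+1}$. Hence the local zeta function is (compare [KU])
$$Z_0=\mathbb L^{-n}\sum_{w\in\mathbb Z^d_{>0}}\chi(\mathsf M_w;\mathbb L)\,\mathbb L^{-\rho(w)}u^{\langle m,w\rangle}.$$

If $\mathsf M_w$ has a loop, its term vanishes. The remaining $w$ are the lattice points in the relative interiors of certain cones $C_\Psi$ with $\Psi$ positive. On each such relative interior $\mathsf M_w$ is constant.

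The polynomial $\chi(\mathsf M_w;\mathbb L)$ is divisible by $(\mathbb L-1)^{\dim C_\Psi}$. Indeed, for the vector of Lemma 5.1 the direct sum $\mathsf M_w$ has at least $\dim C_\Psi$ non-empty summands, and each contributes a factor $\mathbb L-1$.

### 6.2. A subdivision adapted to $\alpha$

Define the *slope* of a non-zero $v\in\mathbb R^d_{\ge0}$ to be $\rho(v)/\langle m,v\rangle$. It lies in $(0,1]$.

Fix a rational $\alpha\in(0,1]$. In the relative interior of each non-zero face $C$ of $C_\Psi$ choose a lattice vector $v_C$. We choose it with slope different from $\alpha$, unless the slope equals $\alpha$ on all of $C$.

The relative interior of $C_\Psi$ is the disjoint union of the relatively open simplicial cones spanned by $v_{C_1},\dots,v_{C_l}$, taken over all chains $C_1\subsetneq\dots\subsetneq C_l=C_\Psi$ of non-zero faces. Such a cone contributes to $Z_0$ a fraction
$$\frac{(\mathbb L-1)^{\dim C_\Psi}\,R(\mathbb L,u)}{\prod_{i=1}^l\big(1-\mathbb L^{-\rho(v_{C_i})}u^{\langle m,v_{C_i}\rangle}\big)},\qquad R\in\mathbb Z[\mathbb L^{\pm1},u].\tag{1}$$

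**Claim 6.1.** *At most $\mu_f(\alpha)$ of the vectors $v_{C_i}$ have slope $\alpha$.*

*Proof.* Let $v_{C_i}$ be the last of them with this slope, and write $C_i=C_{\Psi'}$. Then $\rho=\alpha\langle m,\cdot\rangle$ on $C_{\Psi'}$, which means that $\alpha m\in\operatorname{aff}\Psi'$. By Claim 5.2, $i\le\dim C_{\Psi'}\le\mu_f(\alpha)$. ∎

### 6.3. Conclusion

Put $\mathbb L=q$, $u=q^{-s}$ in (1) and let $q\to1$. Since $l\le\dim C_\Psi$, the limit is a constant multiple, possibly zero, of
$$\prod_i\big(\rho(v_{C_i})+s\langle m,v_{C_i}\rangle\big)^{-1}.$$
Thus all poles of the topological zeta function are rational and lie in $[-1,0)$, and the pole at $-\alpha$ has order at most $\mu_f(\alpha)$. This proves a).

The ring $\mathbb Z[\mathbb L^{\pm1},u]$ is factorial. Binomials $1-\mathbb L^{-\kappa}u^\lambda$ with different slopes $\kappa/\lambda$ are coprime. Finitely many binomials of slope $\alpha$ all divide a single one, say $\delta_\alpha$. Apply Claim 6.1 to each $\alpha$ separately. It shows that the reduced denominator of $Z_0$ divides $\prod_\alpha\delta_\alpha^{\mu_f(\alpha)}$, which proves b). ∎

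## 7. Proof of Theorem 2.2

Let $\tilde b_W$ be defined by the recursion in the theorem, with $\tilde b=1$ for the trivial group. Let $\tilde\mu_W(\alpha)$ be the multiplicity of its root $-\alpha$. By induction, its roots lie in $(-2,0)$ and are symmetric under $s\mapsto-2-s$.

Reflection arrangements are free [Te]. The Bernstein–Sato polynomial of a reduced free arrangement satisfies $b(-2-s)=\pm b(s)$ [N]. It is therefore enough to prove $\mu_f(\alpha)=\tilde\mu_W(\alpha)$ for rational $0<\alpha\le1$.

For irreducible $W$ and such $\alpha$, the number $\tilde\mu_W(\alpha)$ equals $\max_{W'}\tilde\mu_{W'}(\alpha)$, increased by one if $\alpha d-n\in\mathbb N$.

### 7.1. The upper bound

This part is the usual homogeneity argument. Products are covered by 2.1, so let $W$ be irreducible.

Let $b'$ be the least common multiple of the $b_{W'}$. These are the local polynomials at non-zero points. So the class $z$ of $b'(s)f^s$ modulo $\mathcal D[s]f^{s+1}$ is killed by all monomials of some degree $p$.

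The Euler field $E$ acts on $z$ as multiplication by $sd$. Moreover,
$$\prod_{i=0}^{p-1}(E+n+i)=\sum_{|\gamma|=p}\frac{p!}{\gamma!}\,\partial^\gamma x^\gamma .$$
Hence $b_W$ divides $b'\prod_{i<p}(sd+n+i)$. Induction gives $\mu_f(\alpha)\le\tilde\mu_W(\alpha)$.

### 7.2. Two properties of roots

**Lemma 7.1.** *Let $W$ be irreducible and let $S$ be a proper flat. Then $|S|\le r(S)\,d/n$, and $\mathsf M/S$ is connected.*

*Proof.* Fix an invariant Hermitian form. By Schur's lemma, the orthogonal projections onto the $d$ root lines add up to $d/n$ times the identity. Compress this sum to the span of the roots in $S$ and take the trace. This gives the inequality.

Suppose that $\mathsf M/S$ is disconnected. Then all roots lie in the union of two proper subspaces $V_1,V_2$. Take roots $e\notin V_1$ and $e'\notin V_2$, so that $e\in V_2$ and $e'\in V_1$.

A reflection with root $e$ sends $e'$ to a root $e'+\lambda e$. This root is not in $V_2$, so it is in $V_1$. Hence $\lambda=0$ and $e\perp e'$.

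The span of the roots outside $V_1$ is stable under every reflection, so it is the whole space. It is also orthogonal to $e'$, a contradiction. ∎

### 7.3. The lower bound

We show by induction that there is a chain of flats $\emptyset=S_0\subsetneq\dots\subsetneq S_k$, with $k=\tilde\mu_W(\alpha)$, such that every minor $(\mathsf M|S_j)/S_{j-1}$ is connected and
$$e_j:=\alpha|S_j\setminus S_{j-1}|-\big(r(S_j)-r(S_{j-1})\big)\in\mathbb N .$$

For a product, concatenate the chains of the factors. For irreducible $W$, take the chain of a proper parabolic subgroup with maximal $\tilde\mu_{W'}(\alpha)$, and let $S$ be its last member.

If $\alpha d-n\in\mathbb N$, append the set of all hyperplanes. The new minor is connected by Lemma 7.1. The new number $e_j$ is an integer, and the same lemma gives
$$\alpha(d-|S|)-(n-r(S))\ge(\alpha d/n-1)(n-r(S))\ge0 .$$
This completes the induction.

Let $\Psi$ be the face on which the chain is tight. All the minors involved are loopless, because the $S_j$ are flats. By 5.2, $\Psi$ is positive of codimension $k$, and its affine hull is given by the equations $a(S_j)=r(S_j)$.

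Choose $p\in\mathbb N^d$ with $p(S_j\setminus S_{j-1})=e_j$. Then $\alpha(1,\dots,1)-p\in\operatorname{aff}\Psi$, and Claim 5.2 gives $\mu_f(\alpha)\ge k$. ∎

# PART III: Technical constructions

We return to the setting of Section 4 and prove Claim 4.1.

## 8. Subtractions

### 8.1. Complexes of logarithmic forms

For an integral divisor $B=\sum B_jD_j$, let $A^{p,q}(B)$ be the space of smooth $(0,q)$-forms on $Y$ with values in $\Omega^p_Y(\log D)(-B)$. The total space $A(B)$ is a complex under each of $\nabla_\sigma$ and
$$\nabla_\sigma^\vee=\mathrm d-\mathrm d\log\Phi_\sigma\wedge .$$
The cohomology of $(A^{p,\bullet}(B),\bar\partial)$ is $H^\bullet(Y,\Omega^p_Y(\log D)(-B))$. Every algebraic form on $U$ lies in some $A(B)$. Elements of $A(D)$ are smooth forms on $Y$.

### 8.2. The subtraction operators

Choose closed neighbourhoods of the $D_j$ so small that several of them meet only if the corresponding components meet.

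Cover $D_j$ by charts adapted to $D$, in which $D_j=\{y=0\}$. Glue the fields $y\partial_y$ by a partition of unity along $D_j$. The result is a smooth logarithmic vector field $v_j$ of type $(1,0)$, supported in the chosen neighbourhood. In any adapted chart
$$v_j=y\partial_y+yv',$$
with $v'$ a smooth logarithmic field.

Let $\iota_j$ be contraction with $v_j$, and put $L_j=\nabla_\sigma\iota_j+\iota_j\nabla_\sigma$. This is a local operator, affine in $\sigma$. It commutes with $\nabla_\sigma$ and preserves every $A(B)$.

**Lemma 8.1.** *Put $\lambda=B_j+o_j+\sigma N_j$. Then $L_j-\lambda$ maps $A(B)$ into $A(B+D_j)$.*

*Proof.* The statement is local near $D_j$. The field $yv'$ contributes
$$y\Big(\nabla_\sigma\iota_{v'}+\iota_{v'}\nabla_\sigma+\frac{\mathrm dy}y\wedge\iota_{v'}\Big),$$
which raises the order along $D_j$ by one.

The Lie derivative along $y\partial_y$ kills the coordinate frame of logarithmic forms. It sends a coefficient $y^{B_j}\varphi$ to $y^{B_j}(B_j\varphi+y\partial_y\varphi)$. Finally, $y\partial_y\log\Phi_\sigma\equiv o_j+\sigma N_j$ modulo $y$. ∎

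If $\lambda\ne0$, the *subtraction* $1-L_j/\lambda$ is a chain map $A(B)\to A(B+D_j)$. It is homotopy inverse to the inclusion, with homotopy $\iota_j/\lambda$ on both sides. So for generic $\sigma$ all inclusions between the complexes $(A(B),\nabla_\sigma)$ are quasi-isomorphisms.

### 8.3. Definition of $I_\sigma$

Put $G=\sum\lceil\hat o_j\rceil D_j$. Suppose we are given $\theta_\sigma\in A^n(G)$, polynomial in $\sigma$, with $\nabla^\vee_\sigma\theta_\sigma=0$. It will be chosen in Section 10.

By Stokes' theorem, $\beta\mapsto\int_Y\beta\wedge\theta_\sigma$ is a functional on $H^n(A(D-G),\nabla_\sigma)$. For generic $\sigma$ it extends uniquely to the cohomology of $\bigcup_BA(B)$. This extension is $I_\sigma$. To evaluate it on a closed form, one applies subtractions until the form lies in $A(D-G)$, and then integrates.

Property 1) of Claim 4.1 is clear. For 2), choose $M\ge1-G_j$ for all finite $j$. Then only subtractions along auxiliary components are needed. Their denominators equal $B_j+o_j\ne0$ at $\sigma=0$, so $I_\sigma(\beta)$ is rational and regular there.

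## 9. The leading coefficient

### 9.1. Residues

By 4.1 we have $\nu_j\ge1-G_j$ for $j\notin J$, and $\nu_j=-G_j$ for $j\in J$. Thus
$$\omega\in A\Big(D-G-\sum_{j\in J}D_j\Big).$$

For $j\in J$, let $\operatorname{Res}_j$ be contraction with $y\partial_y$ followed by restriction to $D_j$. It does not depend on the chart. We apply it to forms with values in $\mathcal O(G)$, such as $\omega$, and to forms with values in $\mathcal O(-G)$, such as $\theta$.

At $\sigma=0$ the connections on these two line bundles have zero residue along $D_j$. They therefore restrict to $D_j$, and $\operatorname{Res}_j$ anticommutes with the differentials. It also anticommutes with contractions.

Let $K\subset J$ have $k$ elements. Order it, and denote the iterated residue by $\operatorname{Res}_K$. For $\theta\in A^n(G)$ put
$$\mathcal R(\theta)=\sum_{K\subset J,\ |K|=k}\ \prod_{j\in K}N_j^{-1}\int_{D_K}\operatorname{Res}_K\omega\wedge\operatorname{Res}_K\theta .$$
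The integrands are smooth, because no further component from $J$ meets $D_K$.

Two features of $\mathcal R$ are essential. Its definition involves no connection. And, since $\operatorname{Res}_K\omega$ has type $(n-k,0)$, it depends only on the component of $\theta$ in $A^{k,n-k}(G)$.

**Claim 9.1.** *$I_\sigma(\omega)$ is a Laurent polynomial in $\sigma$, and*
$$I_\sigma(\omega)=\pm(2\pi i)^k\,\mathcal R(\theta_0)\,\sigma^{-k}+O(\sigma^{1-k}).$$

*Proof.* One subtraction is needed along each $D_j$, $j\in J$, and its denominator is $\sigma N_j$. So
$$I_\sigma(\omega)=\int_Y\Big(\prod_{j\in J}\Big(1-\frac{L_j}{\sigma N_j}\Big)\omega\Big)\wedge\theta_\sigma ,$$
with the factors in any fixed order.

By the choice of supports, a product of more than $k$ distinct operators $L_j$, $j\in J$, vanishes. Writing $L_j^0$ for $L_j$ at $\sigma=0$, we see that the coefficient of $\sigma^{-k}$ is
$$(-1)^k\sum_{|K|=k}\ \prod_{j\in K}N_j^{-1}\int_Y\Big(\prod_{j\in K}L^0_j\,\omega\Big)\wedge\theta_0 .$$
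The form in the $K$-th term is supported in the intersection of the neighbourhoods of the $D_j$, $j\in K$. No other component from $J$ meets this set. Each integrand is therefore smooth, by Lemma 8.1.

Write this form as $L_j^0\beta$, where $L_j^0$ is the outermost factor. Since $\beta$ is closed,
$$L^0_j\beta\wedge\theta_0=\mathrm d(\iota_j\beta\wedge\theta_0).$$
The form $\iota_j\beta\wedge\theta_0$ has a logarithmic pole along $D_j$ and is smooth elsewhere. Apply Stokes' theorem outside a shrinking tube around $D_j$. This gives
$$\int_YL^0_j\beta\wedge\theta_0=\pm2\pi i\int_{D_j}\operatorname{Res}_j\beta\wedge\operatorname{Res}_j\theta_0 ,$$
with a sign depending only on $n$.

The operator $\operatorname{Res}_j$ intertwines the remaining $L^0_{j'}$ with the operators of the same kind on $D_j$. We can therefore repeat the step on $D_j$. After $k$ steps we reach the integral over $D_K$, with a sign depending only on $n$ and $k$. ∎

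It remains to find $\theta_\sigma$ with $\mathcal R(\theta_0)\ne0$.

## 10. Constructing $\theta_\sigma$

### 10.1. What we need from Hodge theory

Let $Q$ be a common denominator of $\varepsilon$ and the $a_i$. Let $\tilde U\to U$ be the cyclic étale cover of degree $Q$, possibly disconnected, on which $\hat\Phi$ is a single-valued function. Put $\hat\nabla=\mathrm d-\mathrm d\log\hat\Phi\wedge$.

The residues of $\hat\nabla$ on $\mathcal O(-G)$ are $\lceil\hat o_j\rceil-\hat o_j\in[0,1)$. So $\mathcal O(-G)$ is Deligne's canonical extension. The map $\theta\mapsto\hat\Phi^{-1}\theta$ identifies the cohomology $\mathcal H^\bullet$ of $(A(G),\hat\nabla)$ with an eigenspace of the covering group in $H^\bullet(\tilde U,\mathbb C)$.

We use two classical results, from [De] and [EV, §3].

**(H1)** The spectral sequence
$$H^q\big(Y,\Omega_Y^p(\log D)(-G)\big)\Rightarrow\mathcal H^{p+q}$$
degenerates at $E_1$. The resulting filtration is induced by the Hodge filtration $\mathsf F$ of $H^\bullet(\tilde U)$.

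**(H2)** Iterated residues along normal crossing divisors are morphisms of mixed Hodge structures, after a Tate twist. Every morphism of mixed Hodge structures is strict for $\mathsf F$.

Since $U$ is affine, $\mathcal H^{n+1}=0$. Hence (H1) gives
$$H^q\big(Y,\Omega_Y^p(\log D)(-G)\big)=0\qquad\text{for }p+q=n+1.\tag{2}$$

### 10.2. A form at the log canonical point

**Claim 10.1.** *There is a $\hat\nabla$-closed form $\hat\theta\in\bigoplus_{p\ge k}A^{p,n-p}(G)$ with $\mathcal R(\hat\theta)\ne0$.*

*Proof.* The cover is unramified along the $D_j$, $j\in J$, because $\hat o_j$ is an integer there. It therefore extends to étale covers $\tilde D_K^\circ$ of the strata $D_K^\circ$. We obtain an equivariant morphism of mixed Hodge structures
$$\operatorname{Res}:H^n(\tilde U)\to\bigoplus_{K\subset J,\ |K|=k}H^{n-k}(\tilde D_K^\circ)(-k).$$
It is $(2\pi i)^{-k}$ times integration over small tori. So it commutes with complex conjugation of classes up to the sign $(-1)^k$.

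The target coincides with its own $\mathsf F^k$. By strictness, every class has the same residues as some class in $\mathsf F^k$. Projecting, we see that this holds within each eigenspace.

Put $\eta=\hat\Phi\omega$, a holomorphic $n$-form on $\tilde U$. The class of $\bar\eta$ lies in the eigenspace $\mathcal H^n$. Choose a class in $\mathsf F^k\mathcal H^n$ with the same residues. By (H1) it is represented by a closed form $\hat\theta\in\bigoplus_{p\ge k}A^{p,n-p}(G)$.

Let $X_K$ be a smooth projective compactification of $\tilde D_K^\circ$ which maps to $D_K$ and has normal crossing boundary. Consider the forms
$$\eta_K=\operatorname{Res}_K\eta,\qquad\theta_K=\operatorname{Res}_K(\hat\Phi^{-1}\hat\theta).$$

The form $\eta_K$ is non-zero, because $\nu_j+\hat o_j=0$ for $j\in K$. It is holomorphic on $X_K$, because $\nu_j+\hat o_j>0$ for every other component meeting $D_K$. The form $\theta_K$ is a closed smooth logarithmic form on $X_K$, because $G_j-\hat o_j\ge0$.

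By construction, $\theta_K$ and $(-1)^k\bar\eta_K$ have the same class on $\tilde D_K^\circ$. Smooth logarithmic forms compute the cohomology of this variety. So the difference of the two forms is $\mathrm d\gamma$ for some smooth logarithmic $\gamma$.

Only the component of $\gamma$ of type $(0,n-k-1)$ contributes to $\eta_K\wedge\mathrm d\gamma$, and this component is smooth on $X_K$. Hence $\int\eta_K\wedge\mathrm d\gamma=0$, and
$$Q\int_{D_K}\operatorname{Res}_K\omega\wedge\operatorname{Res}_K\hat\theta=\int_{X_K}\eta_K\wedge\theta_K=(-1)^k\int_{X_K}\eta_K\wedge\bar\eta_K .$$

For the non-empty $D_K$, these numbers are non-zero and all have the same argument. The weights $\prod N_j^{-1}$ are positive, and at least one $D_K$ is non-empty. So $\mathcal R(\hat\theta)\ne0$. ∎

### 10.3. Transport to the given exponents

Let $\theta^k$ be the component of $\hat\theta$ in $A^{k,n-k}(G)$. As it is the first component of a closed form, $\bar\partial\theta^k=0$. Write $\nabla^\vee_\sigma=\partial_\sigma+\bar\partial$, where $\partial_\sigma$ has type $(1,0)$.

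For $p=k,\dots,n-1$ we solve successively
$$\bar\partial\theta^{p+1}=-\partial_\sigma\theta^p,\qquad\theta^{p+1}\in A^{p+1,n-p-1}(G)[\sigma].$$
The right-hand side is $\bar\partial$-closed, by the preceding equation and $\partial_\sigma^2=0$. Its coefficients with respect to $\sigma$ have type $(p+1,n-p)$, so they are $\bar\partial$-exact by (2). At the last step, $\partial_\sigma\theta^n=0$ for reasons of degree.

Thus $\theta_\sigma=\theta^k+\dots+\theta^n$ is polynomial in $\sigma$ and $\nabla_\sigma^\vee$-closed. It has the same component of type $(k,n-k)$ as $\hat\theta$. Therefore
$$\mathcal R(\theta_0)=\mathcal R(\hat\theta)\ne0 .$$
Claim 9.1 now gives property 3) of Claim 4.1. This completes the proofs of Theorems 2.1, 2.2 and 2.3. ∎
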